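# Diophantine exponents of typical algebraic power series in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Roth's theorem fails for algebraic power series over a finite field. Kim, Thakur and Voloch deduced from a conjectural height inequality that a general series of degree $d$ should still have approximation exponent at most $2d/(d-1)$, whereas the unconditional bounds are close to $d/2$. We prove the bound $2d/(d-1)+\varepsilon$, over every finite field, for all series whose minimal polynomial lies outside a fixed hypersurface. We also prove the corresponding form of Schmidt's theorem for polynomials of higher degree, and show that the constants are sharp for infinitely many $d$. The main step is that sufficiently nondegenerate elements of a finite extension of $\mathbb F_q(t)$ have almost the smallest exponent occurring in that extension.

## 1. Introduction

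Throughout, $k$ is a field of characteristic $p$ with $q$ elements, and
$$R=k[t],\qquad K=k(t),\qquad K_\infty=k((1/t)).$$
The absolute value $|f|=e^{\deg f}$ is extended to an algebraic closure $\Omega$ of $K_\infty$. For a vector, a polynomial, or a vector of polynomials over $\Omega$, we write $\|\cdot\|$ for the largest absolute value of a coefficient. This norm is ultrametric, and it is multiplicative on polynomials by Gauss's lemma. A *form* is a homogeneous polynomial.

For $\alpha\in K_\infty$ and $n\ge1$, Mahler's exponent $w_n(\alpha)$ is the supremum of those $w$ for which
$$0<|P(\alpha)|\le\|P\|^{-w}$$
has infinitely many solutions $P\in R[Y]$ of degree at most $n$. The exponent of rational approximation is $E(\alpha)=w_1(\alpha)+1$. If $\alpha$ is algebraic over $K$ of degree $d>n$, the classical arguments of Dirichlet and Liouville give
$$n\le w_n(\alpha)\le d-1.\tag{1.1}$$

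For real algebraic numbers the lower bound is the true value, by the theorems of Roth [R] and Schmidt [S1]. Roth's theorem also holds for power series in characteristic zero [U]. In characteristic $p$, however, Mahler [M2] observed that the upper bound can be attained. In fact every rational number greater than $2$ equals $E(\alpha)$ for some algebraic $\alpha$ [S2, T1]. We refer to [L, T2] for surveys.

These examples are built from the Frobenius map, and one would like to know how a typical algebraic series behaves. Following work of Osgood [O1], Lasjaunias and de Mathan proved a bound of Thue's strength.

**Theorem 1.1** ([LM]). *Let $\alpha\in K_\infty$ have degree $d\ge2$. If $\alpha$ is not the image of any $\alpha^{p^r}$, $r\geq1$, under an element of $\mathrm{PGL}_2(K)$, then $E(\alpha)\le\lfloor d/2\rfloor+1$.*

Kim, Thakur and Voloch [KTV] attached curves over $K$ to $\alpha$, and bounded $E(\alpha)$ in terms of the ranks of their Kodaira–Spencer maps. Their unconditional bounds again grow linearly with $d$. Assuming a characteristic $p$ version of Vojta's height inequality, they obtained
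$$E(\alpha)\le \frac{2d}{d-1}$$
when the Thue curve of $\alpha$ has maximal Kodaira–Spencer rank. This predicts that general algebraic series approach Roth's bound as their degree grows. To our knowledge, no bound of size $o(d)$ has been proved even for a positive proportion of the series of degree $d$ over a given finite field.

We prove this prediction unconditionally, with the same constant up to $\varepsilon$ and with a more elementary meaning of "general". The *height* of $\alpha$ is the norm of its minimal polynomial, taken with coprime coefficients in $R$.

**Theorem 1.2.** *Let $d\ge2$ and $\varepsilon>0$. There is a nonzero form $D\in k[c_0,\dots,c_d]$ with the following property. If $\alpha\in K_\infty$ has degree $d$ and its minimal polynomial $\sum c_iY^i$ satisfies $D(c_0,\dots,c_d)\ne0$, then*
$$w_n(\alpha)\le\frac{n(d+1)}{d-n}+\varepsilon\qquad(1\le n<d).\tag{1.2}$$
*In particular,*
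$$E(\alpha)\le\frac{2d}{d-1}+\varepsilon .$$
*Among the elements of $K_\infty$ of degree $d$ and height at most $e^H$, the proportion violating (1.2) is $O(q^{-H})$.*

For fixed $n$, the constant in (1.2) tends to Schmidt's value $n$ as $d\to\infty$. In general it cannot be lowered.

**Theorem 1.3.** *Let $1\le n<d$. Suppose that $p\nmid d$ and that $n+1$ divides $d+1$. Then for every nonzero form $D\in K[c_0,\dots,c_d]$ there is $\alpha\in K_\infty$ of degree $d$ whose minimal polynomial satisfies $D\neq0$ and for which*
$$w_n(\alpha)\ge\frac{n(d+1)}{d-n}.$$
*Thus $2d/(d-1)$ is the best constant for $E(\alpha)$ in Theorem 1.2 whenever $d$ is odd and prime to $p$.*

Behind both results is the fact that the exponent of a typical series is essentially determined by the field it generates. Let $L\subset K_\infty$ be an extension of $K$ of degree $d$. It is separable, because $K^{1/p}=K(t^{1/p})$ is linearly disjoint from $K_\infty$. Let $\sigma_1,\dots,\sigma_d$ be its $K$-embeddings into $\Omega$.

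We call $\alpha\in L$ *$s$-nondegenerate* if no nonzero form of degree $s$ with coefficients in $\bar k$ vanishes at $(\sigma_1\alpha,\dots,\sigma_d\alpha)$. Here $s\ge1$. The same then holds for forms of smaller degree, and $\alpha$ generates $L$. For $1\le n<d$ put
$$w_n(L)=\inf\{w_n(\beta):\ \beta\in L,\ [K(\beta):K]>n\}.$$

**Theorem 1.4.** *Let $L\subset K_\infty$ have degree $d$ over $K$, and let $1\le n<d$. Then:*

(a) *every $s$-nondegenerate $\alpha\in L$ satisfies*
$$w_n(L)\le w_n(\alpha)\le w_n(L)+nd^3/s;$$

(b) *$w_n(L)\le n(d+1)/(d-n)$.*

The elements of $L\cong K^d$ that fail to be $s$-nondegenerate lie on a hypersurface (Lemma 5.1). So a single element with a small exponent controls almost the whole field.

**Corollary 1.5.** *Suppose that $L$ contains an element $\beta$ of degree greater than $n$ with $w_n(\beta)=n$. Then for every $\varepsilon>0$, all $\alpha\in L$ outside a hypersurface satisfy $w_n(\alpha)\le n+\varepsilon$.*

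By (1.1), this applies whenever $L$ has a subfield of degree $n+1$. For $n=1$ it also applies when $L$ contains a series with bounded partial quotients, such as the cubic of Baum and Sweet [BS].

In §2 we introduce the generic element of $L$, a linear form in $d$ indeterminates, and show that its approximations specialize to approximations of every element of $L$. In §3 we bound its exponent by differentiating with respect to the indeterminates. In §4 we go in the opposite direction: the Frobenius map and the geometry of numbers turn approximations of one nondegenerate element into approximations of the generic element. The theorems are deduced in §5, and §6 lists some open questions.

Several ingredients have well-known precedents. Generalized Wronskians are used in [R]. Spaces of monomials of large degree in the targets, whose dimension barely changes when the degree goes up by one, are the device of Osgood [O2] and Steinmetz [St]. Wang [W] used them for an effective Roth theorem in characteristic zero. The transport of approximations by Frobenius goes back to Mahler [M2]; see also [V].

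## 2. The generic element of a field

In §§2–4 we fix $L$, $d$ and $n$ as in Theorem 1.4, and take $\sigma_1$ to be the inclusion. Let $\tilde L\subset\Omega$ be the Galois closure of $L$, and let $G=\mathrm{Gal}(\tilde L/K)$.

Choose a basis $\omega_1,\dots,\omega_d$ of $L$ over $K$ and indeterminates $\mathbf x=(x_1,\dots,x_d)$. Put
$$\xi_i=\sigma_i(\omega_1)x_1+\dots+\sigma_i(\omega_d)x_d,\qquad \xi=\xi_1 .$$
By separability, $\xi_1,\dots,\xi_d$ are linearly independent. The group $G$ acts on $\tilde L[\mathbf x]$ through the coefficients and permutes the $\xi_i$ transitively; we write $\tau\xi_i=\xi_{\tau(i)}$. The elements of $L$ are the values $\xi(\mathbf u)$ with $\mathbf u\in K^d$, and we call $\xi$ the *generic element*.

For $\mathbf a=(a_0,\dots,a_n)\in\Omega[\mathbf x]^{n+1}$ write
$$\mathbf a[\xi]=a_0+a_1\xi+\dots+a_n\xi^n .$$
Observe that
$$\mathbf a\in K[\mathbf x]^{n+1}\smallsetminus\{0\}\quad\Longrightarrow\quad \mathbf a[\xi]\neq0.\tag{2.1}$$
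Indeed, otherwise $\sum a_jY^j$ would have the $d>n$ distinct roots $\xi_1,\dots,\xi_d$.

Call $v>0$ *admissible* if there are an integer $\ell$ and a sequence of nonzero vectors $\mathbf a\in R[\mathbf x]^{n+1}$, all of degree at most $\ell$ in $\mathbf x$, along which
$$\|\mathbf a[\xi]\|\to0\qquad\text{and}\qquad\|\mathbf a[\xi]\|\le\|\mathbf a\|^{-v}.\tag{2.2}$$
Only finitely many such vectors have norm below a given bound, so (2.1) forces $\|\mathbf a\|\to\infty$. Let $v_n(L)$ be the supremum of the admissible numbers, or $0$ if there are none.

**Proposition 2.1.** *One has $v_n(L)\le w_n(L)$.*

*Proof.* Let $\beta=\xi(\mathbf u)$ have degree greater than $n$, and choose $c\in R\smallsetminus\{0\}$ with $c\mathbf u\in R^d$. Let $\mathbf a$ run through a sequence as in (2.2), and expand
$$\mathbf a(\mathbf u+\mathbf y)=\sum_\nu\mathbf a_\nu\mathbf y^\nu,\qquad \mathbf a_\nu=(a_{\nu,0},\dots,a_{\nu,n})\in K^{n+1}.$$
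Take $\nu$ of least total degree with $\mathbf a_\nu\ne0$. By minimality, the coefficient of $\mathbf y^\nu$ in
$$\mathbf a[\xi](\mathbf u+\mathbf y)=\sum_j a_j(\mathbf u+\mathbf y)\,\big(\beta+\xi(\mathbf y)\big)^j$$
is $\sum_j a_{\nu,j}\beta^j$. Hence $P(Y)=c^\ell\sum_j a_{\nu,j}Y^j$ is a nonzero element of $R[Y]$ satisfying
$$\|P\|\ll\|\mathbf a\|,\qquad|P(\beta)|\ll\|\mathbf a[\xi]\|,$$
with constants independent of $\mathbf a$. The values $P(\beta)$ are nonzero and tend to zero, so infinitely many distinct $P$ occur. They satisfy $|P(\beta)|\ll\|P\|^{-v}$, and therefore $w_n(\beta)\ge v$. ∎

## 3. An upper bound for the generic element

We use $\xi_1,\dots,\xi_d$ as coordinates on $\tilde L[\mathbf x]$. For $\nu\in\mathbb Z_{\ge0}^d$, let $\partial^\nu$ be the Hasse derivative in these coordinates, defined by
$$g(\xi_1+\eta_1,\dots,\xi_d+\eta_d)=\sum_\nu(\partial^\nu g)\,\eta^\nu .$$
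These operators extend to $\tilde L(\mathbf x)$ and obey the Leibniz rule. For $\tau\in G$ one has $\tau\partial^\nu=\partial^{\tau\nu}\tau$, where $\tau\nu$ is the permuted multi-index. If $\nu_1=0$, then $\partial^\nu$ commutes with multiplication by $\xi$.

The next lemma provides a nonzero generalized Wronskian that involves few of the variables.

**Lemma 3.1.** *Let $\mathbf a\in K[\mathbf x]^{n+1}$ be nonzero. Let $W\subset K^{n+1}$ be the span of its coefficient vectors, and put $r=\dim W$. There are a set $I\subset\{1,\dots,d\}$ with $|I|\le r-1$ and multi-indices $\nu^1,\dots,\nu^r$ supported in $I$ such that*
$$\partial^{\nu^1}\mathbf a\wedge\dots\wedge\partial^{\nu^r}\mathbf a\neq0 .$$

*Proof.* Let $V_I$ be the span over $\tilde L(\mathbf x)$ of the vectors $\partial^\nu\mathbf a$ with $\nu$ supported in $I$. Then $\dim V_\varnothing=1$. All derivatives of $\mathbf a$ lie in $W\otimes\tilde L(\mathbf x)$. Conversely, Taylor's formula expresses the coefficient vectors of $\mathbf a$ as combinations of its derivatives over $\tilde L[\mathbf x]$. Thus $\dim V_{\{1,\dots,d\}}=r$.

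Suppose that $V_{I\cup\{i\}}=V_I$ for every $i$. By the Leibniz rule, $V_I$ is then stable under all Hasse derivatives in each variable. It therefore contains every $\partial^\nu\mathbf a$ and has dimension $r$. So, as long as $\dim V_I<r$, we can increase the dimension by adding one index to $I$. Starting from $I=\varnothing$, we reach dimension $r$ in at most $r-1$ steps. ∎

**Proposition 3.2.** *One has $v_n(L)\le n(d+1)/(d-n)$.*

*Proof.* Let $v$ be admissible, and let $\mathbf a$ run through a sequence as in (2.2). The implied constants below are independent of $\mathbf a$.

On polynomials of degree at most $\ell+n$, the operators $\partial^\nu$ are given by finitely many fixed matrices over $\tilde L$. Hence $\|\partial^\nu g\|\ll\|g\|$ for such polynomials. Moreover, one fixed nonzero element of $R$ multiplies all coefficients of all the $\partial^\nu\mathbf a$ into the integral closure of $R$.

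Take $W,r,I,\nu^1,\dots,\nu^r$ from Lemma 3.1, and let $\Delta$ be the nonzero exterior product given there. Taking the norm from $\tilde L$ to $K$ of a nonzero coefficient of $\Delta$, we get
$$\prod_{\tau\in G}\|\tau\Delta\|\gg1 .\tag{3.1}$$
Since $\tau\mathbf a=\mathbf a$, we have $\tau\Delta=\partial^{\tau\nu^1}\mathbf a\wedge\dots\wedge\partial^{\tau\nu^r}\mathbf a$. Thus
$$\|\tau\Delta\|\ll\|\mathbf a\|^r\qquad\text{for all }\tau\in G.\tag{3.2}$$
We claim that
$$\|\tau\Delta\|\ll\|\mathbf a\|^{r-1}\|\mathbf a[\xi]\|\qquad\text{if }1\notin\tau(I).\tag{3.3}$$

Let $\iota_j$ denote contraction of exterior products with the $j$th coordinate functional, and put $\iota=\sum_{j=0}^n\xi^j\iota_j$. If $1\notin\tau(I)$, then
$$\iota(\partial^{\tau\nu^i}\mathbf a)=\partial^{\tau\nu^i}\big(\mathbf a[\xi]\big)\qquad(1\le i\le r).$$
Expanding the contraction of $\tau\Delta$ gives $\|\iota(\tau\Delta)\|\ll\|\mathbf a\|^{r-1}\|\mathbf a[\xi]\|$.

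On the other hand, $\tau\Delta=g\,\mathbf w$, where $g\in\tilde L[\mathbf x]$ and $\mathbf w$ generates the line $\bigwedge^rW$. The vector $\mathbf w$ does not involve $\mathbf x$, and the $\xi^j$ are forms of distinct degrees. Hence
$$\|\iota\mathbf w\|=\max_j\|\xi\|^j\|\iota_j\mathbf w\|\ge\min(1,\|\xi\|)^n\,\|\mathbf w\| .$$
By Gauss's lemma, $\|\iota(\tau\Delta)\|=\|g\|\,\|\iota\mathbf w\|\gg\|\tau\Delta\|$. This proves (3.3).

By transitivity, the proportion of $\tau\in G$ with $1\in\tau(I)$ is $|I|/d$. Combining (2.2) and (3.1)–(3.3), and using $|I|\le r-1\le n$, we obtain
$$1\ll\|\mathbf a\|^{\,r-(v+1)(1-|I|/d)}\le\|\mathbf a\|^{\,n+1-(v+1)(1-n/d)} .$$
Since $\|\mathbf a\|\to\infty$, it follows that $v+1\le(n+1)d/(d-n)$, which is the assertion. ∎

## 4. Frobenius descent and lattices

For a power $Q$ of $p$, let $\tilde L^{(Q)}$ be the subfield of $Q$th powers in $\tilde L$. We begin with a standard fact.

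**Lemma 4.1.** *If $y_1,\dots,y_N\in\tilde L$ are linearly independent over $\bar k$, then they are linearly independent over $\tilde L^{(Q)}$ for all large $Q$.*

*Proof.* Let $U_Q\subset\tilde L^N$ be the $\tilde L$-span of the linear relations among the $y_i$ that have coefficients in $\tilde L^{(Q)}$. These spaces decrease as $Q$ grows, so they eventually equal one space $U$. The reduced echelon basis of $U$ has entries in $\tilde L^{(Q)}$ for every large $Q$. Such an entry, if nonzero, has no zeros or poles, so all the entries lie in $\bar k$. The basis vectors are thus relations over $\bar k$, and $U=0$. ∎

For $g\in\Omega[\mathbf x]$, let $g^{[Q]}$ be obtained by raising each coefficient of $g$ to the power $Q$. The next lemma says that, in degrees up to $s$, an $s$-nondegenerate element behaves like a Frobenius twist of $\xi$.

**Lemma 4.2.** *Let $\alpha\in L$ be $s$-nondegenerate. There are a power $Q$ of $p$, an element $c\in R\smallsetminus\{0\}$, a constant $C\geq1$, and a ring homomorphism $\Phi:\Omega[\mathbf x]\to\Omega$ such that:*

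(i) *$\Phi(\xi)=\alpha$, and $\Phi(\lambda)=\lambda^Q$ for $\lambda\in\Omega$;*

(ii) *$|\Phi(g)|\le C\|g\|^Q$ if $g$ has degree at most $s$;*

(iii) *$c\,\Phi(g)\in R$ if $g\in R[\mathbf x]$ has degree at most $s$;*

(iv) *$\Phi(g)\ne0$ if $g\in K[\mathbf x]$ is a nonzero form of degree at most $s$.*

*Proof.* By Lemma 4.1 we can choose $Q$ so that, for each $\ell\le s$, the monomials of degree $\ell$ in $\sigma_1\alpha,\dots,\sigma_d\alpha$ are linearly independent over $\tilde L^{(Q)}$.

The matrix $(\sigma_i(\omega_j)^Q)$ is invertible, so $\omega_1^Q,\dots,\omega_d^Q$ is again a basis of $L$. Write $\alpha=\sum u_j\omega_j^Q$ with $\mathbf u\in K^d$, and set
$$\Phi(g)=g^{[Q]}(\mathbf u).$$
This is a ring homomorphism satisfying (i). Properties (ii) and (iii) hold with $C=\max(1,\|\mathbf u\|)^s$ and with $c$ the $s$th power of a common denominator of $\mathbf u$.

Finally, $\Phi(\xi_i)=\sigma_i\alpha$ for every $i$. A form $g$ as in (iv) can be written as $\Gamma(\xi_1,\dots,\xi_d)$, with $\Gamma$ a nonzero form over $\tilde L$. Then $\Phi(g)=\Gamma^{[Q]}(\sigma_1\alpha,\dots,\sigma_d\alpha)$, which is nonzero by the choice of $Q$. ∎

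We also need Mahler's analogue of Minkowski's second theorem.

**Theorem 4.3** ([M1]). *For every $\gamma\in\mathrm{GL}_M(K_\infty)$ there is a basis $\mathbf b_1,\dots,\mathbf b_M$ of $R^M$ with $\prod_i\|\gamma\mathbf b_i\|=|\det\gamma|$.*

**Proposition 4.4.** *If $\alpha\in L$ is $s$-nondegenerate, then $w_n(\alpha)\le v_n(L)+nd^3/s$.*

*Proof.* If $s<nd^2$ this follows from (1.1), so assume $s\ge nd^2$.

For $0\le j\le n$, let $\Lambda_j$ be the $R$-module of forms of degree $s-n+j$ in $R[\mathbf x]$, and let $m_j$ be its rank. Put
$$\Lambda=\Lambda_0\oplus\dots\oplus\Lambda_n,\qquad M=m_0+\dots+m_n,\qquad m=m_n,\qquad\theta=m_0/m .$$
Then
$$1\geq\theta=\prod_{j=1}^n\frac{s-n+j}{s-n+j+d-1}\ge1-\frac{nd}s\ge\frac n{n+1},\tag{4.1}$$
and consequently
$$M-m_0\le nm\le(n+1)m_0\le M.\tag{4.2}$$

Take $Q,c,C,\Phi$ from Lemma 4.2, and a positive integer $C_1$ with $e^{C_1}>C|c|$. Fix $w$ with $0<w<w_n(\alpha)$. For arbitrarily large $h$ there is $P=\sum_{j=0}^nP_jY^j\in R[Y]$ with
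$$\|P\|=e^h,\qquad|P(\alpha)|\le e^{-wh}.$$
From each such $P$ we shall construct an approximation to $\xi$. Implied constants are independent of $P$.

*Step 1: a lattice.* Put
$$A=\lfloor wh/Q\rfloor-C_1,\qquad B=\lceil h/Q\rceil+C_1,$$
and take $h$ so large that $A>0$. For $\mathbf z=(z_0,\dots,z_n)\in\Lambda\otimes K_\infty$, define
$$\gamma\mathbf z=\big(t^{-A}z_0,\ t^B(z_1-\xi z_0),\ \dots,\ t^B(z_n-\xi^nz_0)\big).$$
This is a block triangular automorphism of $\Lambda\otimes K_\infty$. Theorem 4.3 gives a basis $\mathbf b_1,\dots,\mathbf b_M$ of $\Lambda$ with $\|\gamma\mathbf b_i\|=e^{-\mu_i}$, where
$$\mu_1\ge\dots\ge\mu_M,\qquad\sum_{i=1}^M\mu_i=m_0A-(M-m_0)B.\tag{4.3}$$

*Step 2: the short vectors lie in a small subspace.* Suppose that $\mathbf z\in\Lambda$ and $\|\gamma\mathbf z\|\le1$. By Lemma 4.2(i),
$$S(\mathbf z):=\sum_{j=0}^nP_j\Phi(z_j)=P(\alpha)\Phi(z_0)+\sum_{j=1}^nP_j\Phi(z_j-\xi^jz_0).$$
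By (ii),
$$|c\,S(\mathbf z)|\le C|c|\max\big(e^{-wh+AQ},\,e^{h-BQ}\big)\le C|c|\,e^{-C_1Q}<1 .$$
By (iii), $c\,S(\mathbf z)\in R$. Therefore $S(\mathbf z)=0$.

The map $S$ is additive on $\Lambda\otimes K$ and satisfies $S(\lambda\mathbf z)=\lambda^QS(\mathbf z)$, so its kernel is a $K$-subspace. Choose $j$ with $P_j\neq0$. By (iv), the kernel meets $\Lambda_j\otimes K$ trivially, so its dimension is at most $M-m_j\le nm$. It follows that $\mu_i<0$ for $i>nm$. With (4.2) and (4.3) this yields
$$\sum_{i=1}^{nm}\mu_i\ge\sum_{i=1}^M\mu_i\ge m(\theta A-nB).\tag{4.4}$$

*Step 3: vectors independent over $K(\mathbf x)$.* A $\rho$-dimensional subspace of $K(\mathbf x)^{n+1}$ projects injectively to some $\rho$ of the coordinates. Its intersection with $\Lambda\otimes K$ therefore has dimension at most $\rho m$ over $K$. Hence, for $1\le l\le n$, the vectors $\mathbf b_1,\dots,\mathbf b_{(l-1)m+1}$ have rank at least $l$ over $K(\mathbf x)$.

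We can thus choose $\mathbf z^1,\dots,\mathbf z^n\in\Lambda$, linearly independent over $K(\mathbf x)$, with $\|\gamma\mathbf z^l\|\le\exp(-\mu_{(l-1)m+1})$. Since the $\mu_i$ are nonincreasing, (4.4) gives
$$\prod_{l=1}^n\|\gamma\mathbf z^l\|\le\exp\Big(-\frac1m\sum_{i=1}^{nm}\mu_i\Big)\le e^{\,nB-\theta A}.\tag{4.5}$$

*Step 4: their cross product.* Define $\mathbf a\in R[\mathbf x]^{n+1}$ by the identity
$$\sum_{j=0}^n a_jy_j=\det(\mathbf y,\mathbf z^1,\dots,\mathbf z^n).$$
Then $\mathbf a\ne0$, and its degree in $\mathbf x$ is at most $ns$. Put $\boldsymbol\xi=(1,\xi,\dots,\xi^n)$ and write $\mathbf z^l=z^l_0\boldsymbol\xi+\mathbf r^l$. By the definition of $\gamma$,
$$\|z_0^l\|\le e^A\|\gamma\mathbf z^l\|,\qquad\|\mathbf r^l\|\le e^{-B}\|\gamma\mathbf z^l\| .$$
We have $\mathbf a[\xi]=\det(\boldsymbol\xi,\mathbf r^1,\dots,\mathbf r^n)$, so (4.5) gives
$$\|\mathbf a[\xi]\|\le e^{-\theta A}\ll e^{-\theta wh/Q}.$$
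In the expansion of $\mathbf z^1\wedge\dots\wedge\mathbf z^n$, each nonzero term contains $\boldsymbol\xi$ at most once. Hence
$$\|\mathbf a\|\ll e^{A-(n-1)B}\,e^{nB-\theta A}\ll e^{(1+(1-\theta)w)h/Q}.$$

Letting $h\to\infty$, we see that every positive number below $\theta w/(1+(1-\theta)w)$ is admissible. Using $w\le d-1$ and (4.1), we conclude that
$$v_n(L)\ge\frac{\theta w}{1+(1-\theta)w}\ge w-(1-\theta)w(w+1)\ge w-\frac{nd^3}s .$$
It remains to let $w$ tend to $w_n(\alpha)$. ∎

## 5. Nondegenerate series and sharp examples

Let $k'$ be the extension of $k$ of degree $d!$. Let $\Pi_s$ be the product of all nonzero forms of degree $s$ in $d$ variables over $k'$. Permutations of the variables, and automorphisms of $k'/k$, permute the factors. So $\Pi_s$ is a nonzero symmetric form with coefficients in $k$. It does not depend on $L$.

**Lemma 5.1.** *An element $\alpha\in L$ is $s$-nondegenerate if and only if $\Pi_s(\sigma_1\alpha,\dots,\sigma_d\alpha)\ne0$. In particular, the elements that are not $s$-nondegenerate lie on a hypersurface of $L\cong K^d$.*

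*Proof.* The constant field $k_1=\tilde L\cap\bar k$ has degree dividing $d!$ over $k$, so $k_1\subset k'$. The fields $\tilde L$ and $\bar k$ are linearly disjoint over $k_1$. Hence a linear relation over $\bar k$ among the monomials of degree $s$ in the $\sigma_i\alpha$ implies one over $k'$. This proves the first assertion.

The second follows because $\Pi_s(\xi_1,\dots,\xi_d)$ is a nonzero polynomial in $\mathbf x$. ∎

*Proof of Theorem 1.4 and Corollary 1.5.* Part (a) follows from Propositions 2.1 and 4.4. Since $K$ is infinite, Lemma 5.1 shows that $L$ contains $s$-nondegenerate elements for every $s$. Letting $s\to\infty$ in Proposition 4.4 gives $w_n(L)\le v_n(L)$, and so
$$w_n(L)=v_n(L).$$
Part (b) is now Proposition 3.2. The corollary follows from (a) and Lemma 5.1. ∎

*Proof of Theorem 1.2.* Choose $s\ge d^4/\varepsilon$ and let $N=\deg\Pi_s$. By the theorem on symmetric polynomials, there is a nonzero form $D\in k[c_0,\dots,c_d]$ of degree $N$ such that
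$$D(c_0,\dots,c_d)=c_d^{\,N}\,\Pi_s(\alpha_1,\dots,\alpha_d)\qquad\text{whenever}\qquad\sum c_iY^i=c_d\prod(Y-\alpha_i).$$
If $D$ does not vanish at the minimal polynomial of $\alpha$, then $\alpha$ is $s$-nondegenerate in $K(\alpha)$. Theorem 1.4 then gives (1.2).

It remains to count. The form $D$ has at most $Nq^{d(H+1)}$ zeros in $R^{d+1}$ of norm at most $e^H$. So there are $O(q^{dH})$ exceptions of height at most $e^H$. We must show that $K_\infty$ contains $\gg q^{(d+1)H}$ elements of degree $d$ and height at most $e^H$.

Consider the polynomials $F=\sum_{i=0}^d c_iY^i\in R[Y]$ of degree $d$ that are Eisenstein at $t$ and satisfy
$$\|F\|=|c_1|=e^H>|c_0|.$$
For large $H$ there are $\gg q^{(d+1)H}$ of them. Each is irreducible over $K$. Each has a root in $K_\infty$, by Hensel's lemma applied to $t^{-H}F$ at $Y=0$.

The number of these $F$ whose content has degree at least $J$ is at most
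$$\sum_{j\ge J}q^j\,q^{(d+1)(H+1-j)}\ll q^{(d+1)H-dJ}.$$
So for a suitable fixed $J$, at least half of them have content of degree less than $J$. At most $q^J$ of the latter are multiples of the same minimal polynomial, and the lower bound follows. ∎

For sharpness we start from an example of Osgood [O1] that attains Liouville's bound, and spread its approximations over the field it generates.

*Proof of Theorem 1.3.* Since $p\nmid d$, there is $g\in K_\infty$ with $g^d=1+1/t$ and $|g-1|=e^{-1}$. The field $L=K(g)$ has degree $d$, by Eisenstein's criterion at $t+1$.

Let $Q$ run through the powers of $p$ congruent to $1$ modulo $d$, and put
$$y_Q=\Big(\frac t{t+1}\Big)^{(Q-1)/d}.$$
Then $g^Q=g/y_Q$ and $|y_Q|=1$, so
$$|g-y_Q|=|g^Q-1|=e^{-Q}.$$

Let $l=(d-n)/(n+1)$, which is a positive integer. Let $\beta\in L$ have degree greater than $n$. As $(l+1)(n+1)=d+1$, the products $g^i\beta^j$ with $0\le i\le l$ and $0\le j\le n$ are linearly dependent over $K$. So there is a nonzero $\Psi\in R[Z,Y]$, of degree at most $l$ in $Z$ and at most $n$ in $Y$, with $\Psi(g,\beta)=0$.

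For large $Q$ the polynomial
$$P_Q(Y)=(t+1)^{l(Q-1)/d}\,\Psi(y_Q,Y)\in R[Y]$$
is nonzero, and
$$\|P_Q\|\ll e^{lQ/d},\qquad0<|P_Q(\beta)|\ll e^{lQ/d-Q}.$$
Hence
$$w_n(\beta)\ge\frac dl-1=\frac{n(d+1)}{d-n}.$$
In particular, equality holds in Theorem 1.4(b) for this field.

Now let $D$ be a nonzero form. The elementary symmetric functions of $\xi_1,\dots,\xi_d$ are algebraically independent. So the value of $D$ at the coefficients of $\prod_i(Y-\xi_i)$ is a nonzero polynomial in $\mathbf x$. Choose $\mathbf u\in K^d$ at which neither this polynomial nor $\prod_{i<j}(\xi_i-\xi_j)$ vanishes. Then $\alpha=\xi(\mathbf u)$ has the required properties. ∎

## 6. Further remarks and open questions

**6.1.** Theorem 1.2 also bounds approximation by algebraic elements. Suppose that $\alpha$ satisfies (1.2). Let $\beta\in\Omega$ be algebraic of degree at most $n$ over $K$, with primitive minimal polynomial $P$ and with $|\alpha-\beta|\le1$. Then $|P(\alpha)|\ll\|P\|\,|\alpha-\beta|$, and therefore
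$$|\alpha-\beta|\gg\|P\|^{-\frac{(n+1)d}{d-n}-2\varepsilon}.$$

**6.2.** We have not shown that, for fixed $d$ and $q$, almost all series of degree $d$ satisfy $E(\alpha)\le2+\varepsilon$. By Theorem 1.4 this is a question about fields: is $w_1(K(\alpha))$ close to $1$ for most $\alpha$ of large height? Theorem 1.3 shows that, at least for odd $d$ prime to $p$, a positive answer cannot come from removing a hypersurface from the space of minimal polynomials.

**6.3.** What is the supremum of $w_n(L)$ over fields of degree $d$ in the cases not covered by Theorem 1.3? For example, when $n=1$ and $d=4$, we do not know whether the constant $8/3$ in the bound for $E(\alpha)$ can be lowered.

**6.4.** Our hypothesis concerns algebraic relations with constant coefficients among the conjugates of $\alpha$, while that of [KTV] concerns first-order deformations. We do not prove the height inequality conjectured there. Nor do we know whether maximal Kodaira–Spencer rank alone implies $E(\alpha)\le2d/(d-1)$, or whether Theorem 1.2 holds with $\varepsilon=0$.
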